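\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\eps{\varepsilon}
\newcommand\FF{{\mathcal F}}
\newcommand\GG{{\mathcal G}}
\newcommand\LL{{\mathcal L}}
\newcommand\QQ{{\mathcal Q}}
\newcommand\RR{{\mathcal R}}
\newcommand\TT{{\mathcal T}}
\newcommand\VV{{\mathcal V}}
\newcommand\Nt{|\!|\!|}
\newcommand\step[1]{\smallskip\noindent{\it #1}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Keller-Segel equation at the critical mass]{Sharp long time asymptotics for the parabolic-parabolic Keller-Segel equation at the critical mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic-parabolic Keller-Segel equation in the plane with mass $8\pi$ and an arbitrary relaxation time $\eps>0$. The data have finite second moment and are neither small nor symmetric.

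(1) For $\eps\le1/2$, every solution is asymptotic to a single expanding Liouville bubble. Its squared radius is equivalent to $A\,t^{2\eps}(\log t)^{-1-\gamma/(1-2\eps)}$ when $\eps<1/2$, and equals $t\exp(-(1+o(1))\sqrt{2\gamma\log t})$ when $\eps=1/2$. The number $\gamma=\gamma(\eps)$ is determined by a linear ordinary differential equation.

(2) For $\eps>1/2$, the maximal density is eventually comparable to $1/t$, with constants independent of the solution. These constants diverge like $\exp((\gamma(1/2)+o(1))/(2\eps-1))$ as $\eps\downarrow1/2$. Moreover, all data close to a datum of mass $8\pi$, including the supercritical ones, give global solutions with the same decay.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Keller-Segel equation and its critical mass}
The Keller-Segel (KS) system
\begin{equation}\label{KS}
\partial_tf=\Delta f-\nabla\cdot(f\nabla u),\qquad \eps\,\partial_tu=\Delta u+f,\qquad x\in\R^2,
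\end{equation}
models cells of density $f\ge0$ which diffuse and climb the gradient of a chemical signal $u\ge0$ that they produce. The parameter $\eps$ is the relaxation time of the signal. The mass $M=\int f$ is conserved.

The parabolic-elliptic model $\eps=0$ is by now well understood for data with finite second moment. Solutions blow up in finite time if $M>8\pi$ and converge to a self-similar solution if $M<8\pi$ \cite{BDP,EM}. For $M=8\pi$ there is a family of steady states, the \emph{bubbles}
\[
U_{\lambda,z}(x)=\frac{8\lambda^2}{(\lambda^2+|x-z|^2)^2},\qquad\lambda>0,\ z\in\R^2 .
\]
At this mass, Blanchet, Carrillo and Masmoudi \cite{BCM} proved that the cells aggregate into a Dirac mass in infinite time. Solutions which do so along a bubble with $\lambda^2\sim c/\log t$ were constructed in \cite{GhM,DDDMW}. Buseghin and Collot \cite{BC} recently showed that all solutions follow this law.

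Much less is known when $\eps>0$. Solutions are global for $M<8\pi$ \cite{CC}. Carrapatoso and Mischler \cite{CM} proved their uniqueness, and the local stability of the self-similar profile for small $\eps$ in the radial class; the symmetry assumption was removed in \cite{ACM}. The convergence theorem of Corrias, Escobedo and Matos \cite{CEM} takes the decay $\|f(t)\|_\infty\le C/t$ as a hypothesis, which is verified in \cite{BGK,CEM} in perturbative regimes. Hosono \cite{Ho2} obtained a uniform bound for radial solutions of any subcritical mass when the signal is degraded. Biler, Corrias and Dolbeault \cite{BCD} found that self-similar solutions have mass at most $8\pi$ when $\eps\le1/2$, but may have larger mass when $\eps$ is large.

For $M=8\pi$ and $\eps=1$, global existence is due to Mizoguchi \cite{Mi} and, without moment assumption, to Hosono \cite{Ho1}. These works do not describe the long time behaviour, which is the subject of this paper. The answer differs from the parabolic-elliptic one for every $\eps>0$. The cells do not aggregate, and the way in which they spread changes at $\eps=1/2$.

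\subsection{Main results}
We consider nonnegative data $(f_0,u_0)$ for which
\[
\Nt(f_0,u_0)\Nt:=\|(1+|x|^2)f_0\|_1+\|f_0\|_\infty+\|u_0\|_1+\|\nabla u_0\|_2+\|\nabla u_0\|_\infty<\infty .
\]
The usual contraction argument on Duhamel's formula gives a unique maximal solution. It is smooth and positive after the initial time, depends on the datum in a locally Lipschitz way, and can be continued as long as this norm stays bounded. The two $L^\infty$ conditions are only a convenience, since rougher solutions satisfy them at positive times \cite{CM,CEM,Ho1}.

For $0<\eps\le1/2$, let $\chi$ be the unique solution on $(0,\infty)$ of
\begin{equation}\label{ode}
4s\chi''+(4-8e^{-\eps s/4}-s)\chi'+(1-2\eps)\chi=-4,\qquad0\le\chi(s)\le s,
\end{equation}
and set
\[
\gamma(\eps):=4\big(\eps^2-\chi''(0)\big).
\]
We show in Appendix~\ref{app} that $\gamma$ is well defined, that $\gamma>4\eps^2$, and that $\gamma\le4\eps^2+2\eps^2/(1-2\eps)$ for $\eps<1/2$.

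\begin{theo}\label{th1}
Let $0<\eps\le1/2$ and $M=8\pi$. The solution is global, and
\[
\mu(t)^2f(t,\mu(t)\,\cdot)\longrightarrow U_{1,0}\quad\text{in }L^1\cap L^\infty(\R^2)\text{ as }t\to\infty,
\]
where, for some $A=A(f_0,u_0,\eps)>0$,
\[
\mu(t)^2=\begin{cases}
A\,t^{2\eps}\,(\log t)^{-1-\frac{\gamma(\eps)}{1-2\eps}}&\text{if }\eps<1/2,\\[1mm]
t\,\exp\big(-(1+o(1))\sqrt{2\gamma(1/2)\log t}\,\big)&\text{if }\eps=1/2.
\end{cases}
\]
In particular $\|f(t)\|_\infty\sim8\mu(t)^{-2}$.
\end{theo}

Formally setting $\eps=0$ in the first line gives back the law $c/\log t$ of \cite{GhM,DDDMW,BC}.

\begin{theo}\label{th2}
Let $\eps>1/2$. There is a constant $C_\eps$, depending only on $\eps$, with the following properties.

{\rm(i)} Every solution of mass $8\pi$ is global and satisfies
\begin{equation}\label{heat}
C_\eps^{-1}\le t\,\|f(t)\|_\infty\le C_\eps\qquad\text{for all large }t.
\end{equation}

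{\rm(ii)} For every $R$ there is $\delta>0$ such that the same conclusion holds for all data with $\Nt(f_0,u_0)\Nt\le R$ and $|M-8\pi|\le\delta$.

{\rm(iii)} Given $\eta>0$, if $\eps$ is close enough to $1/2$, every solution of mass $8\pi$ satisfies
\[
\big|(2\eps-1)\log\big(t\|f(t)\|_\infty\big)-\gamma(1/2)\big|\le\eta\qquad\text{for all large }t.
\]
\end{theo}

By (ii), in the classical case $\eps=1$, no datum of mass $8\pi$ lies on the boundary of the set of global data, however concentrated it is. We do not prove that the solutions of Theorem~\ref{th2} converge to a self-similar profile.

\smallskip
The exponent $2\eps$ has a simple origin. Seen from the scale $\sqrt t$, a small aggregate is a point source of strength $8\pi$, for which $\eps\partial_tu\approx2\eps/t$ near the source. This term acts as a uniform repulsive background, and makes the second moment of the aggregate grow at the rate $2\eps/t$. When $2\eps>1$ the aggregate is therefore driven back to the scale $\sqrt t$. The two terms of $\gamma$ come from the lag of the signal inside the bubble and from the deformation of its tail.

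The proof rests on an energy measured relative to this point source. Its main ingredient, Proposition~\ref{PL}, bounds the deficit in the logarithmic Hardy-Littlewood-Sobolev inequality by its dissipation. We combine it with two logarithmic gains: the second moment of a bubble is much larger than $\lambda^2$, and moving a small bubble costs much dissipation. No spectral analysis around the bubble is needed.

Several ideas are borrowed. Deducing stability of the logarithmic Hardy-Littlewood-Sobolev inequality from the Gui-Moradifam inequality \cite{GuM} by duality follows Carlen \cite{Ca}. Lower bounds come from Nash's logarithmic functional \cite{Na}. Energy is controlled by dissipation, in the radial subcritical setting, in \cite{Ho2}. The last section follows the scheme of persistence theory \cite{HW}.

Section~\ref{sec2} contains the functional inequalities and Section~\ref{sec3} the a priori estimates. Section~\ref{sec4} describes the flow near the Dirac mass. Theorems~\ref{th1} and \ref{th2}(iii) are proved in Section~\ref{sec5}, and the rest of Theorem~\ref{th2} in Section~\ref{sec6}.

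\smallskip\noindent{\it Notation.} We put $\kappa(x)=-\frac1{2\pi}\log|x|$ and $s=|x|^2$. Radial functions are written as functions of $s$, and a prime on them means $d/ds$. Constants depend only on $\eps$ and on the indicated parameters. In Sections~\ref{sec2}--\ref{sec5} they are uniform for $\eps$ in a right neighbourhood of $1/2$.

\section{Functional inequalities}\label{sec2}

In this section $f$ is smooth, positive and bounded, with mass $8\pi$ and $m_2:=\int f|x|^2<\infty$. We set
\[
\FF=\int f\log f-\frac12\int f\,\kappa*f-\FF_0,\qquad S=\nabla\log f-\nabla\kappa*f,\qquad J=\int f|S|^2,
\]
and assume $J<\infty$. The functional $\FF$ is invariant under translations and dilations, and $\FF_0$ is chosen so that it vanishes on bubbles. For a bubble, $S=0$. Expanding the square gives
\begin{equation}\label{fisher}
\int|\nabla f|^2/f\le J+2\int f^2.
\end{equation}

\subsection{A virial identity}
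For a Lipschitz vector field $\xi$, the classical symmetrization (see \cite{SS}) reads
\begin{equation}\label{sym}
\int fS\cdot\xi=-\int f\,\nabla\cdot\xi+\frac1{4\pi}\iint\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}f(x)f(y).
\end{equation}
In particular $\int fS=0$. We call $h\in C^1([0,\infty))$ \emph{admissible} if $|h|+(1+s)|h'|\le C$ and $|h-h(0)-sh'|\le Cs^2$.

\begin{lem}\label{virial}
If $h$ is admissible, then
\[
\int fS\cdot xh=2\int f\,(h-h(0)-sh')+\QQ_h(f),\qquad\QQ_h(f)=\iint k_h(x,y)f(x)f(y),
\]
with $|k_h(x,y)|\le C_h\min(1,|x|)\min(1,|y|)$.
\end{lem}

\begin{proof}
Write $h_x=h(|x|^2)$. For $\xi=xh$, the quotient in \eqref{sym} equals $h_x+h_y-h(0)+4\pi k_h$, where
\[
4\pi k_h=(h_x-h_y)\frac{y\cdot(x-y)}{|x-y|^2}-(h_y-h(0)).
\]
This kernel is symmetric. For $|y|\le|x|$ we have $|h_x-h_y|\le C|x-y|\min(|x|,|x|^{-1})$, which gives the bound. Finally $\nabla\cdot\xi=2h+2sh'$.
\end{proof}

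Let $\alpha(R)=\int_{|x|>R}f$ and $\bar\alpha(R)=R^{-1}\int_0^R\alpha=\int f\min(1,|x|/R)$. For $h_R=R^2/(R^2+s)$ we have $h_R-1-sh_R'=-(1-h_R)^2$. Lemma~\ref{virial} and scaling give
\begin{equation}\label{tail}
\alpha(R)\le C\bar\alpha(R)^2+2\Big(J\int f|x|^2h_R^2\Big)^{1/2}.
\end{equation}

\subsection{Distance to the bubbles}
Let $H(f|U)=\int f\log(f/U)$. For any density $U$ of mass $8\pi$, Jensen's inequality gives
\begin{equation}\label{ent}
\int fF\le H(f|U)+8\pi\log\Big(\frac1{8\pi}\int Ue^F\Big),\qquad
\int_Df\le\frac{H(f|U)+8\pi\log2}{\log(1+8\pi/\int_DU)} .
\end{equation}
For positive numbers $f,U$ and $\zeta=\sqrt f-\sqrt U$, we have
\begin{equation}\label{hell}
f\log(f/U)-f+U\asymp\zeta^2\log(2+\zeta^2/U).
\end{equation}
A bubble $U$ is twice the pull-back of the area of $\mathbb S^2$ by a stereographic projection. With $F_U=\frac1{8\pi}\int UF$, the Moser-Trudinger inequality \cite{Mo} thus reads
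\begin{equation}\label{MT}
\int U\exp\big(c|F-F_U|^2/\|\nabla F\|_2^2\big)\le C.
\end{equation}
We call a density \emph{balanced} for $U$ if its image on $\mathbb S^2$ has centre of mass $0$. Put $\Gamma(\phi)=8\pi\log(\frac1{8\pi}\int Ue^\phi)$. The theorem of Gui and Moradifam \cite{GuM} states that
\begin{equation}\label{GM}
\Gamma(\phi)\le\tfrac14\|\nabla\phi\|_2^2\qquad\text{if $\phi_U=0$ and $Ue^\phi$ is balanced.}
\end{equation}

\begin{lem}\label{stab}
There is a bubble $U=U_{\lambda,z}$ such that, with $\nabla\phi=\nabla\kappa*(f-U)$,
\[
\|\nabla\phi\|_2^2\le4\FF,\qquad H(f|U)\le3\FF .
\]
\end{lem}

\begin{proof}
The function $\kappa*f+4\log(1+|x|)$ is bounded, so we may define $\Pi=8\pi e^{\kappa*f}/\int e^{\kappa*f}$. By Hersch's lemma \cite{He}, a conformal map of $\mathbb S^2$ moves the centre of mass of any density to $0$. Up to a rotation, this map is induced by $x\mapsto z+\lambda x$. Hence $\Pi$ is balanced for some bubble $U$. Normalize $\phi$ by $\phi_U=0$. Then $\Pi$ is a multiple of $Ue^\phi$, $\int f\phi=\|\nabla\phi\|_2^2$, and
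\begin{equation}\label{split}
\FF=H(f|U)-\tfrac12\|\nabla\phi\|_2^2=H(f|\Pi)+\tfrac12\|\nabla\phi\|_2^2-\Gamma(\phi).
\end{equation}
Both bounds follow from \eqref{GM}.
\end{proof}

From now on $U,\lambda,z,\phi,\Pi$ are these objects. By \eqref{ent},
\begin{equation}\label{loc}
\FF\le B\ \text{ and }\ \int_{|x|<r}f\ge4\pi\quad\Longrightarrow\quad\lambda+|z|\le C_B\,r .
\end{equation}

\subsection{Control of the deficit by its dissipation}

\begin{lem}\label{large}
We have $\FF\le C\log(2+m_2J)$.
\end{lem}

\begin{proof}
By scaling, assume $\|f\|_2=1$. Then, for any $x_0$,
\begin{equation}\label{crude}
\FF\le C+4\int f\log(1+|x-x_0|).
\end{equation}
This settles the case $J\ge\delta$, for any fixed $\delta>0$.

Consider a sequence with $\|f_k\|_2=1$ and $J(f_k)\to0$. By \eqref{fisher}, $\sqrt{f_k}$ is bounded in $H^1$, and its $L^4$ norm is $1$. After translations and extraction, $f_k$ therefore converges in $L^1_{loc}$ to a density of mass $M'>0$. For compactly supported $\xi$, the kernel in \eqref{sym} is bounded and vanishes at infinity, so we can pass to the limit. Letting $\xi$ tend to $x$ with bounded Lipschitz constant gives $-2M'+M'^2/4\pi=0$. Hence $M'=8\pi$, and the sequence is tight.

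Consequently there are $\delta,R_0$ such that, if $J\le\delta$, then $C\bar\alpha(R_0)\le1/2$, where $C$ is the constant in \eqref{tail} and the tails are computed around a suitable $x_0$. We have $|x_0|^2\le C(1+m_2)$. For $R\ge R_0$, \eqref{tail} gives
\[
R\frac{d\bar\alpha}{dR}=\alpha-\bar\alpha\le-\frac12\bar\alpha+CR\sqrt J,
\]
so $\bar\alpha(R)\le C(R^{-1/2}+R\sqrt J)$. Using this up to $R=J^{-1/3}$, and monotonicity beyond, we get $\alpha(R)\le C(R^{-1/2}+J^{1/6})$. Also $\alpha(R)\le C(1+m_2)R^{-2}$. The integral in \eqref{crude} equals $\int_0^\infty\alpha(R)(1+R)^{-1}dR$, which is at most
\[
C+CJ^{1/6}\log(2+m_2)\le C\log(2+m_2J).\qedhere
\]
\end{proof}

\begin{prop}\label{PL}
For every $B$ there is $C_B$ such that, if $\FF\le B$, $\lambda\le1$ and $K\ge C_B$, then
\[
\FF\le(K^{-1/3}+C_B\lambda^2)J+K\Big(\lambda^2+\int f\log(1+|x-z|^4)\Big)+e^{-K^{100}}.
\]
\end{prop}

\begin{proof}
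Constants may depend on $B$. We may assume $z=0$, and $\lambda^2J\le\delta$ for a small $\delta=\delta(B)$, since otherwise $\FF\le B\lambda^2J/\delta$. In Steps 1--3 we rescale to $\lambda=1$.

\step{Step 1. Hardy inequality.} By \eqref{ent}, $\int f\log_+f+\int f\log(2+|x|)\le C$. The entropy bound gives $\int f^2\le\frac14\int|\nabla f|^2/f+C$ (see \cite[Section 2.2]{CM}), so $\|f\|_2\le C$ by \eqref{fisher}. Since $f-U$ has mass zero and
\[
\Big|\log\frac{|x-y|}{1+|x|}\Big|\le C\log(2+|y|)+\log_-|x-y|,
\]
we get $\|\phi\|_\infty\le C$. Thus $\Pi\asymp U$.

We use the Hardy-Poincar\'e inequality $\int(F-c)^2U(1+s)^{-1}\le C\int|\nabla F|^2U$, where $c$ is the mean of $F$ for the weight $U(1+s)^{-1}$ \cite{BDGV}. Take $F=\sqrt{f/\Pi}$, for which $J=4\int\Pi|\nabla F|^2$ and $0\le c\le C$. With $\zeta=\sqrt f-c\sqrt\Pi$ and $Z=\int\zeta^2$, we obtain
\begin{equation}\label{hardy}
\int\frac{\zeta^2}{1+s}\le CJ,\qquad\int\zeta^4\le CJZ .
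\end{equation}
The second bound is the Gagliardo-Nirenberg inequality for $(F-c)\sqrt U$.

\step{Step 2. Mass of the tail.} Let $R=J^{-1/4}$. From $f\le C(U+\zeta^2)$ and \eqref{hardy},
\[
\int f|x|^2h_R^2\le C\log R,\qquad\bar\alpha(R)\le\alpha(R)+C/R .
\]
Since $\alpha(R)\le C/\log R$ is small, \eqref{tail} yields $\alpha(R)\le CR^{-2}\sqrt{\log R}$. Using \eqref{hardy} on $|x|<R$, we conclude that
\begin{equation}\label{Z}
Z\le C\big(J\log(1/J)\big)^{1/2}.
\end{equation}

\step{Step 3. Coercivity.} We claim that $\|\nabla\phi\|_2\to0$ as $\delta\to0$. Along a sequence with $J\to0$, \eqref{Z} gives $c\to1$ and $\|f-\Pi\|_1\to0$. As $\phi$ is bounded in $L^\infty\cap H^2_{loc}$, a subsequence of $\Pi$ converges in $L^1$ to a balanced solution of $-\Delta\log\Pi=\Pi$. All solutions of finite mass are bubbles \cite{CL}, and the only balanced bubble is $U$. Hence $\|\nabla\phi\|_2^2=\int(f-U)\phi\to0$.

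By \eqref{MT} and the balance condition, the component of $\phi$ on the spherical harmonics of degree one is $O(\|\nabla\phi\|_2^2)$. The next eigenvalue of $-U^{-1}\Delta$ is $3$, so
\[
\Gamma(2\phi)-\Gamma(\phi)=\frac32\int U\phi^2+O(\|\nabla\phi\|_2^3)\le\frac23\|\nabla\phi\|_2^2
\]
for small $\delta$. By \eqref{ent}, $\|\nabla\phi\|_2^2=\int f\phi\le H(f|\Pi)+\Gamma(2\phi)-\Gamma(\phi)$. Since $\Gamma\ge0$, \eqref{split} gives $\FF\le3H(f|\Pi)$. Moreover $H(f|\Pi)\le\int(f\log\frac f{c^2\Pi}-f+c^2\Pi)$. By \eqref{hell},
\[
\FF\le C\int\zeta^2\log(2+\zeta^2/U).
\]

\step{Step 4. Conclusion.} We return to $\lambda\le1$ and set $y=J/\lambda^2$ and $b=\int f\log(1+s^2)$. We have $U\ge\lambda^2(1+s)^{-2}$ and $\zeta^2\le f+CU$. Jensen's inequality for the measure $\zeta^2dx$ and \eqref{hardy} give
\[
\FF\le CZ\log(2+y)+C(\lambda^2+b).
\]
Splitting at $|x|=r$ gives $Z\le C(r^2J+r^{-4}(\lambda^2+b))$ for $\lambda\le r\le1$; for $r<\lambda$ this bound is trivial. If $y\le K^{400}$, we conclude by taking $r=K^{-1/5}$.

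If $y>K^{400}$, we use \eqref{Z} with $J$ replaced by $\lambda^2J=J^2/y$:
\[
Z\log(2+y)\le CJy^{-1/2}\log y\,\big(\log y+\log_+(1/J)\big)^{1/2}.
\]
When $J\ge e^{-\sqrt y}$ this is at most $CJy^{-1/4}\log y\le J/K$. Otherwise it is at most $C\sqrt J\le Ce^{-K^{200}/2}$.
\end{proof}

\section{A priori estimates in self-similar variables}\label{sec3}

\subsection{The energy relative to a point source}
Until the last step of Section~\ref{sec6} we take $M=8\pi$. We place the initial time at $t=1$, which does not affect the theorems, and set
\[
f(t,x)=t^{-1}g(\tau,x/\sqrt t),\qquad u(t,x)=v(\tau,x/\sqrt t),\qquad\tau=\log t .
\]
The system for $(g,v)$ is autonomous, and a dot means $d/d\tau$. The quantities of Section~\ref{sec2} now refer to $g(\tau)$.

The signal emitted by the source $8\pi\delta_0$ is $V(x)=2\int_0^1e^{-\eps|x|^2/4r}\,dr/r$. Define $Q$ and $\Phi$ by
\[
Q=2\eps e^{-\eps s/4},\qquad\nabla\Phi=4(1-e^{-\eps s/4})\frac xs,\qquad\Phi(0)=0 .
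\]
Then $\Delta\Phi=Q$ and $\nabla V=\nabla\Phi-4x/s$. We measure the distance of $v$ to $V$ through
\[
w=v-V,\qquad q=\Delta v+g-Q,\qquad P=\nabla\kappa*g+\nabla\Phi-\nabla v .
\]
The field $P\in H^1$ is a gradient and $\nabla\cdot P=-q$, so $\|\nabla P\|_2=\|q\|_2$. We have
\begin{gather}
\eps(\partial_\tau-\tfrac12x\cdot\nabla)w=q=\Delta w+g-8\pi\delta_0,\label{weq}\\
\nabla v=\nabla\log U+\nabla\Phi+\nabla\phi-P,\label{gradv}\\
\frac d{d\tau}\int g\varphi=-\int g\,(S+P-\nabla\Phi+x/2)\cdot\nabla\varphi\qquad\text{if }|\nabla\varphi|\le C(1+|x|).\label{weak}
\end{gather}
We define
\begin{gather*}
E=\FF+\tfrac12\|P\|_2^2,\qquad X=E+\|w\|_1^2,\\
Y=\int g|S+P|^2+\frac1\eps\|q\|_2^2,\qquad N=\int g\sqrt{\log(1+s)} .
\end{gather*}

\begin{lem}
For $\eta>0$ and $\tau\ge\tau_0$,
\begin{gather}
\dot E=-Y+\int g(S+P)\cdot\nabla\Phi\le-\frac12Y+\frac12\int g|\nabla\Phi|^2,\label{energy}\\
|P_U|^2+J\le C(1+\FF)Y,\label{JY}\\
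\|P\|_2^2\le\eta Y+C_\eta(\|w\|_1^2+N^2),\label{Pbd}\\
\|w(\tau)\|_1\le e^{-(\tau-\tau_0)}\|w(\tau_0)\|_1+C\sup_{[\tau_0,\tau]}N .\label{wbd}
\end{gather}
\end{lem}

\begin{proof}
Both terms of $E$ are dilation invariant, so we may differentiate in the original variables. There $\partial_tf=\nabla\cdot j$, where $j$ corresponds to $g(S+P-\nabla\Phi)$. Since $t^{-1}Q(x/\sqrt t)$ is annihilated by $\eps\partial_t-\Delta$, we have $\partial_tq=\eps^{-1}\Delta q+\nabla\cdot j$. The derivatives of $\FF$ and of $\frac12\|P\|_2^2=\frac12\|q\|_{\dot H^{-1}}^2$ are therefore $-\int j\cdot S$ and $-\eps^{-1}\|q\|_2^2-\int j\cdot P$. This is \eqref{energy}.

By \eqref{ent} and \eqref{MT}, $\int g|P-P_U|^2\le C(1+\FF)\|q\|_2^2$. Since $\int gS=0$, we also have $|\int gP|^2\le8\pi Y$. These two bounds give \eqref{JY}.

For \eqref{Pbd}, write $\|P\|_2^2=c\int|\hat q|^2|k|^{-2}dk$. The frequencies $|k|>R$ contribute at most $R^{-2}\|q\|_2^2$. For the others, use $|\hat q|\le|k|^2\|w\|_1+\int g|e^{-ik\cdot x}-1|$, Minkowski's inequality, and $\int_{|k|<R}|e^{-ik\cdot x}-1|^2|k|^{-2}dk\le C_R\log(1+s)$.

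Finally, \eqref{wbd} follows from Duhamel's formula for \eqref{weq} in the original variables, together with $\|e^{t\Delta}(\delta_x-\delta_0)\|_1\le C\min(1,|x|/\sqrt t)$.
\end{proof}

\begin{prop}\label{apriori}
If $\Nt(f_0,u_0)\Nt\le R$, then on the interval of existence
\begin{equation}\label{Bbd}
E+m_2+\|v\|_1+\int_\tau^{\tau+1}Y\le C+C_Re^{-c\tau}.
\end{equation}
\end{prop}

\begin{proof}
Integrating the equation for $u$ gives $\|v\|_1\le Re^{-\tau}+8\pi/\eps$. By \eqref{weak}, $\dot m_2\le-m_2/2+2Y+C$. Since $\nabla\Phi$ is bounded,
\[
\frac d{d\tau}\Big(E+\frac{m_2}8\Big)\le-\frac Y4-\frac{m_2}{16}+C .
\]
Lemma~\ref{large} and \eqref{JY} give $\FF\le C\log(2+m_2(1+\FF)Y)$. With \eqref{Pbd}, this yields $E\le C(1+m_2+Y+\|v\|_1^2)$. We conclude by Gronwall's lemma, as $0\le E$ and $E(0)\le C_R$.
\end{proof}

We call a solution \emph{$B$-bounded} if the left-hand side of \eqref{Bbd} never exceeds $B$.

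\subsection{Regularity, lower bounds and global existence}

\begin{lem}\label{reg}
Let the solution be $B$-bounded and $0<r\le1$. If $\lambda\ge r$ on $[\tau-r^2,\tau]$, then at time $\tau$
\[
r^2\|g\|_\infty+r^{5/2}[g]_{C^{1/2}}+r\|\nabla v\|_\infty\le C_B .
\]
\end{lem}

\begin{proof}
Return to \eqref{KS} and take $re^{\tau/2}$ as unit of length. On a time interval of length between $1/2$ and $1$, the quantities $\int f\log_+f$ and $\iint|\Delta u+f|^2$ are bounded. By \eqref{gradv}, $\nabla u$ is bounded in $L^2+L^\infty$. For $y=\int f^3$ we have
\[
\frac{dy}{dt}=-\frac83\|\nabla f^{3/2}\|_2^2+2\int f^4-2\int f^3(\Delta u+f).
\]
As in \cite[Lemma 3.1]{CM}, the entropy bound and the Gagliardo-Nirenberg inequalities give $dy/dt\le-cy^{3/2}+C\|\Delta u+f\|_2^2\,y+C$. Hence $y\le C$ on the second half of the interval. Duhamel's formula then bounds, in turn and on smaller intervals, $\nabla u$ in $L^\infty$, $f$ in $L^\infty$, and $f$ in $C^{1/2}$.
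\end{proof}

Let $\varphi\in C_c^\infty$ with $\|\varphi\|_2=1$, and let $\mathbf b=\nabla v-x/2$. Then
\begin{equation}\label{nash}
\frac d{d\tau}\int\varphi^2\log g=\int(\varphi\nabla\log g-2\nabla\varphi)\cdot(\varphi\nabla\log g-\varphi\mathbf b)\ge-\int\big|\nabla\varphi-\tfrac12\varphi\mathbf b\big|^2,
\end{equation}
and $\int\varphi^2g\ge\exp\int\varphi^2\log g$. We measure the spread of $g$ by
\[
\VV=\iint\min(1,|x-y|)\,g(x)g(y).
\]

\begin{lem}\label{prop}
Solutions are global. If a solution is $B$-bounded and $\VV(\tau_0)\ge\delta>0$, then for all $T,R\ge1$ there is $c=c(B,\delta,T,R)>0$ such that
\[
\min(\VV,\lambda)\ge c\ \text{ on }[\tau_0,\tau_0+T],\qquad g\ge c\ \text{ on }[\tau_0+1,\tau_0+T]\times\{|x|\le R\}.
\]
\end{lem}

\begin{proof}
We argue on the interval of existence. By \eqref{ent}, a lower bound on $\VV$ implies one on $\lambda$. By \eqref{loc} there is $R_0=R_0(B)\ge1$ such that the ball $|x|\le R_0$ always contains $z$ and half of the mass.

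Since $|\dot\VV|\le C_B(1+\sqrt Y)$, we have $\VV\ge\delta/2$ on $[\tau_0,\tau_0+c_1]$ for some $c_1=c_1(B,\delta)\le1$. By Lemma~\ref{reg}, $\nabla v$ is bounded on the second half of this interval. The Gaussian lower bound for equations with bounded drift \cite{Ar}, applied to \eqref{KS}, gives $g(\tau_0+c_1)\ge c$ on $|x|\le3R_0$.

Take $\varphi$ supported in $2R_0<|x|<3R_0$. By \eqref{gradv}, $\nabla v$ is bounded in $L^2$ of this annulus, whatever the value of $\lambda$. By \eqref{nash}, the mass in the annulus stays bounded below up to time $\tau_0+T$. So do $\VV$ and $\lambda$. Lemma~\ref{reg} and the Gaussian lower bound then give the bound on $g$.

In particular $\|g\|_\infty+\|\nabla v\|_\infty$ stays bounded in finite time. So does $\|\nabla v\|_2\le\|P\|_2+\|\nabla\kappa*(g-Q)\|_2$. The solution is therefore global.
\end{proof}

\section{The flow near the Dirac mass}\label{sec4}

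\subsection{Two moments}
On radial functions, the generator of a cell moving in the field of the point source is
\[
\LL=\Delta+(\nabla V-x/2)\cdot\nabla=4s\partial_s^2+(4-8e^{-\eps s/4}-s)\partial_s .
\]
Let $\Theta=s^2/(1+s)$ and $\nu_0=(1-2\eps)_+$. For $\eps\le1/2$, $\chi$ is the solution of \eqref{ode}. For $\eps>1/2$, $\chi$ denotes the solution corresponding to $\eps=1/2$. The next lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{weights}
{\rm(i)} There are $\nu_1>\nu_0$ and $\vartheta\asymp\Theta$ such that $\vartheta'$ is admissible, $|\nabla\vartheta|^2\le C\vartheta$ and $\LL\vartheta\le-\nu_1\vartheta$.

{\rm(ii)} The function $\chi'$ is admissible and $\chi'(0)=1$. We have $\chi\ge c\log(1+s)$, $\chi=o(s)$ at infinity, $|\nabla\chi|^2\le C\chi$, and
\[
-\nu_0\chi\le\LL\chi+4\le C\chi,\qquad|\LL\chi+4-(2\eps-1)\chi|\le C(2\eps-1)_+\Theta .
\]

{\rm(iii)} There is $\varphi_*\in C_c^\infty(\R^2\setminus\{0\})$ with $\|\varphi_*\|_2=1$ and
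\[
\nu_2:=\int\big|\nabla\varphi_*-\tfrac12\varphi_*(\nabla V-x/2)\big|^2<2 .
\]
\end{lem}

We set
\[
m=\int g\chi,\qquad a=\int g\vartheta,\qquad b=\int g\log(1+s^2)\le C\min(a,m).
\]
The moment $m$ sees the bubble, while $a$ sees mainly the cells at distance one from it. By \eqref{weak} and Lemma~\ref{virial},
\begin{equation}\label{mom}
\begin{aligned}
\dot m&=\int g(\LL\chi+4)-\QQ_{2\chi'}(g)-\int gP\cdot\nabla\chi,\\
\dot a&=\int g\,\LL\vartheta-\QQ_{2\vartheta'}(g)-\int gP\cdot\nabla\vartheta .
\end{aligned}
\end{equation}
Suppose $\FF\le B$ and $m\le c_B$. Then $\lambda^2+|z|^2+N^2\le C_Bm$ by \eqref{loc}. For $K\ge C_B$, Proposition~\ref{PL}, \eqref{JY} and \eqref{Pbd} give
\begin{equation}\label{master}
3E\le\tfrac12Y+C_BK(b+\lambda^2+|z|^2)+C(\|w\|_1^2+N^2)+3e^{-K^{100}}.
\end{equation}

\begin{lem}\label{entry}
Given $B$ and $\delta_1>0$, there are $\delta_0,T_0>0$ with the following property. If a $B$-bounded solution satisfies $m\le\delta_0$ on $[\tau-T_0,\tau]$, then $X(\tau)+m(\tau)\le\delta_1$.
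\end{lem}

\begin{proof}
By \eqref{energy} and \eqref{master}, $\dot E+3E\le C_BKm+C\|w\|_1^2+3e^{-K^{100}}$. Use \eqref{wbd}, and choose first $K$, then $\delta_0$ and $T_0$.
\end{proof}

\subsection{Estimates on a time interval of fixed length}
If $(g,v)$ is a solution, so is $(g,v)(\tau,x+e^{-(\tau-\tau_0)/2}z(\tau_0))$. We call this operation \emph{recentring at time $\tau_0$}. It is a translation in the original variables.

\begin{prop}\label{window}
Let $T\ge1$. Assume that $z(0)=0$ and that $\sigma:=X(0)+m(0)$ is small enough, depending on $T$. Put
\begin{gather*}
L=\log(1/\sigma),\qquad K=L^{1/50},\qquad d=K\sqrt{\sigma/L},\\
\beta=X(0)+\min(a(0),m(0)),\qquad\RR=d^2+d\sqrt\beta .
\end{gather*}
Then on $[0,T]$, with $C_0$ independent of $T$,
\begin{gather}
\lambda+|z|+N\le C_Td,\qquad\int_0^TY+L|z|^2\le C_T(\beta+d^2),\label{W0}\\
X\le C_0e^{-2\tau}X(0)+C_TK\big(\min(a(0),m(0))+\RR\big),\label{W1}\\
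a\le e^{-(\nu_0+\nu_1)\tau/2}a(0)+C_T\RR,\label{W2}\\
e^{-\nu_0\tau}m(0)-C_T\RR\le m\le C_T(m(0)+\RR),\label{W3}\\
|m-e^{(2\eps-1)\tau}m(0)|\le C_T(a(0)+\RR).\label{W4}
\end{gather}
At $\tau=T$, the bounds \eqref{W1}--\eqref{W4} also hold after recentring at time $T$.
\end{prop}

\begin{proof}
Constants may depend on $T$. We work on the largest interval $[0,T']\subset[0,T]$ on which $X+m\le\sigma':=K^2\sigma$. Once \eqref{W1} and \eqref{W3} are proved there, they give $X+m\le CK\sigma<\sigma'$, so that $T'=T$.

\step{Step 1. Static estimates.} We have $\lambda+|z|\le C\sqrt{\sigma'}$. For $\theta=s/(1+s)$, a direct computation and \eqref{hell} give
\begin{equation}\label{logl}
\begin{gathered}
\int U\theta=8\pi\lambda^2\log\lambda^{-2}+O(\lambda^2+|z|^2),\\
\Big|\Big(\int g\theta\Big)^{1/2}-\Big(\int U\theta\Big)^{1/2}\Big|\le C\sqrt E .
\end{gathered}
\end{equation}
Hence $\lambda^2\log\lambda^{-2}\le C\sigma'$, that is, $\lambda\le Cd$.

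Let $F$ be either $1$ or $|P|/\sqrt Y$. By \eqref{MT} and \eqref{JY}, $\int Ue^{cF^2}\le C$. We claim that, whenever $|\xi|\le C|x|$,
\begin{equation}\label{close}
\int UF|\xi|\le C(\lambda+|z|),\qquad\int|g-U|F|\xi|\le C\sigma^{1/13}\Big(\sigma'+\int g|\xi|^2\Big)^{1/2}.
\end{equation}
The first bound is H\"older's inequality, since $\int U|x|^{3/2}\le C(\lambda+|z|)^{3/2}$. For the second, let $\zeta=\sqrt g-\sqrt U$, so that $|g-U|\le2|\zeta|\sqrt g+(U-g)_+$. Jensen's inequality and \eqref{hell} give
\[
c\int\zeta^2F^2\le\int\zeta^2\log\frac{\zeta^2}U+\|\zeta\|_2^2\log\frac C{\|\zeta\|_2^2}\le C\sigma'L,
\]
which handles the first term. The second contributes at most
\[
\|g-U\|_1^{1/6}\Big(\int UF^6\Big)^{1/6}\Big(\int U|\xi|^{3/2}\Big)^{2/3}\le C\sigma'^{7/12}.
\]

\step{Step 2. Motion of the centre.} Let $\rho=\sigma^{1/4}$ and $\xi(x)=x\,\eta(\log|x|/\log\rho)$, where $\eta$ is smooth, vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty)$. Then $\xi=x$ for $|x|\le\rho$, and
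\[
\|\nabla\xi\|_2^2\le C\rho,\qquad\|\Delta\xi\|_2^2\le C/L .
\]
Put $\xi_\tau(x)=\xi(e^{\tau/2}x)$. By \eqref{weq},
\[
\frac d{d\tau}\int(g-q)\xi_\tau=-\frac d{d\tau}\int w\Delta\xi_\tau=-\frac1\eps\int q\Delta\xi_\tau .
\]
We have $|\int q\xi_\tau|\le\|P\|_2\|\nabla\xi\|_2\le C\sqrt{\sigma'\rho}$. By \eqref{close},
\[
\int g\xi_\tau=8\pi e^{\tau/2}z+O(\lambda^2/\rho+\sigma^{1/13}\sqrt{\sigma'}).
\]
All these errors are $O(d/L)$. Since $z(0)=0$, we obtain
\begin{equation}\label{fric}
L|z|^2\le C\int_0^{T'}Y+Cd^2 .
\end{equation}
By \eqref{energy}, $\dot E+Y/2\le Cm$, so $\int Y\le C\sigma'$. Hence $|z|\le Cd$, and $N\le Cd$ by \eqref{close}.

\step{Step 3. Moments and energy.} In \eqref{mom} the quadratic terms are $O(N^2)$. By \eqref{close},
\[
\Big|\dot m-\int g(\LL\chi+4)\Big|\le C(d^2+d\sqrt Y),\qquad
\dot a\le-\nu_1a+C(d^2+d\sqrt Y+\sigma^{1/13}\sqrt{aY}).
\]
We bound the last term by $\sigma^{1/13}(a+Y)$ and note that $\sigma^{1/13}\int Y\le d^2$. Lemma~\ref{weights} now gives \eqref{W2}--\eqref{W4} with $\RR'=d^2+d(\int Y)^{1/2}$ in place of $\RR$. The rate obtained in \eqref{W2} is in fact $\nu_1-C\sigma^{1/13}$. In particular $b\le C(\min(a(0),m(0))+\RR')$.

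Applying Lemma~\ref{virial} to $\nabla\Phi$, and using \eqref{close}, the identity \eqref{energy} gives
\begin{equation}\label{en2}
\dot E+\tfrac12Y\le C(b+d^2).
\end{equation}
Hence $\int Y\le C(\beta+\RR')$. It follows that $\int Y\le C(\beta+d^2)$ and $\RR'\le C\RR$. With \eqref{fric}, this proves \eqref{W0} and \eqref{W2}--\eqref{W4}.

Since $e^{-K^{100}}=e^{-L^2}\le d^2$, \eqref{master} and \eqref{en2} give $\dot E+3E\le CK(b+d^2)+C\|w\|_1^2$, where the last constant is independent of $T$. Together with \eqref{wbd}, this yields \eqref{W1}.

\step{Step 4. Recentring.} Since $D^2\Phi\in L^2$ and $\nabla V\in L^1$, recentring changes $\sqrt X$ by $O(|z|)$. Since $D^2\chi$ is bounded, \eqref{close} shows that it changes $m$ by at most
\begin{equation}\label{recm}
|z|\int g|\nabla\chi|+C|z|^2\le C|z|\big(\lambda+|z|+\sigma^{1/13}\sqrt{\sigma'}\big)\le Cd^2 .
\end{equation}
In the same way it changes $a$ by at most $Cd^2+\sigma^{1/13}a$. The last term is absorbed by the better rate found in Step 3.
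\end{proof}

\subsection{The moment $m$ eventually dominates}
Fix $\max(1,\nu_2)<\nu'<\nu<2$, and then $T$ such that $C_0e^{-2T}\le\frac12e^{-\nu T}$. Let $\delta_1$ be a sufficiently small constant, and suppose that
\begin{equation}\label{H}
X+m\le\delta_1\ \text{ on }[\tau_*,\tau^*),\qquad\int\varphi_*^2\log g(\tau_*)\ge-A_* .
\end{equation}
For $\tau_k=\tau_*+kT<\tau^*$, we recentre the solution at time $\tau_k$. We denote by $X_k,m_k,a_k,\sigma_k,L_k,K_k,\RR_k$ the resulting initial quantities of Proposition~\ref{window}. By \eqref{loc}, $\sigma_k\le C\delta_1$. Note that $\RR_k\le2\sigma_kL_k^{-0.48}$.

\begin{prop}\label{cone}
Under \eqref{H}, we have $m_k\ge ce^{-A_*-\nu'kT}$ for all $k$. There are $\varrho<1$ and $k_0=k_0(A_*)$ such that, for $k\ge k_0$ with $\tau_{k+1}<\tau^*$,
\begin{gather}
\sigma_k\le L_k^{0.1}m_k,\qquad\RR_k\le2L_k^{-0.38}m_k,\qquad m_{k+1}\asymp m_k,\label{good}\\
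\frac{a_{k+1}}{m_{k+1}}\le\varrho\frac{a_k}{m_k}+C\frac{\RR_k}{m_k},\qquad
\frac{X_{k+1}}{m_{k+1}}\le\varrho\frac{X_k}{m_k}+CK_k\frac{a_k+\RR_k}{m_k}.\label{ratio}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{gradv}, $\nabla v-\nabla V$ is small in $L^2$ on the support of $\varphi_*$. So \eqref{nash} gives $\int\varphi_*^2g(\tau_k)\ge e^{-A_*-\nu'kT}$. As $z$ stays away from this support, the first claim follows.

Call $k$ \emph{good} if $\sigma_k\le L_k^{0.1}m_k$. By \eqref{W1} and \eqref{W3},
\begin{equation}\label{rec}
\sigma_{k+1}\le\tfrac12e^{-\nu T}\sigma_k+CK_k(m_k+\RR_k).
\end{equation}
If $k$ is not good, this gives $\sigma_{k+1}\le e^{-\nu T}\sigma_k$. Since $\nu>\nu'$ and $\sigma_k\ge m_k$, a good index occurs after a number of steps bounded in terms of $A_*$.

If $k$ is good, then $\RR_k\le2L_k^{-0.38}m_k$, and \eqref{W3} gives $m_{k+1}\ge(1-CL_k^{-0.38})e^{-\nu_0T}m_k$. By \eqref{rec}, $\sigma_{k+1}\le\frac23L_k^{0.1}m_{k+1}$ and $L_{k+1}\ge L_k-\log(CK_k)$. Hence $k+1$ is good. Dividing \eqref{W2} and \eqref{W1} by $m_{k+1}$ gives \eqref{ratio}.
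\end{proof}

\section{The law of the bubble. Proof of Theorem~\ref{th1}}\label{sec5}

\subsection{Convergence to the Dirac mass}

\begin{lem}\label{dirac}
If $\eps\le1/2$, then $X+m\to0$ as $\tau\to\infty$. As $\eps\downarrow1/2$, $\limsup_{\tau\to\infty}(X+m)$ tends to $0$, uniformly over all solutions.
\end{lem}

\begin{proof}
Let $\eps\le3/4$ and $\GG=E+\int g(s/2-\Phi)$. Since $0\le\Phi\le\eps s/2$, we have $\GG\asymp E+m_2$. By \eqref{weak} and \eqref{energy},
\[
\dot\GG=-\frac1\eps\|q\|_2^2-\int g\Big|S+P-\nabla\Phi+\frac x2\Big|^2-\frac14\int g\big(s-8(1-e^{-\eps s/4})\big).
\]
Hence $\dot\GG\le C(2\eps-1)_+-c\int g\Theta$. After discarding an initial interval, the solution is $B$-bounded with $B$ independent of the solution.

Fix $\delta>0$. Consider an interval of large length $T_1$, with $(2\eps-1)_+T_1\le1$. It contains a subinterval of length $\sqrt{T_1}$ on which $\iint g\Theta\le C/\sqrt{T_1}$. By \eqref{weak}, $\int g\min(1,|x|)$ is uniformly H\"older continuous in $\tau$, so it is uniformly small on this subinterval. So is $m$, because $m_2\le B$ and $\chi=o(s)$. By Lemma~\ref{entry}, $X$ is small on the second half of the subinterval. Since $m_2\le C(m+\int g\Theta)$, we find there a time at which $\GG\le\delta$, provided $T_1=T_1(\delta)$ is large.

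Therefore $\limsup\GG\le\delta+C(2\eps-1)_+T_1(\delta)$. We conclude with \eqref{wbd}.
\end{proof}

\subsection{The modulation equation}

\begin{prop}\label{law}
Assume \eqref{H} with $\tau^*=\infty$, and let $\Lambda_k=\log(1/m_k)$. For all large $k$,
\begin{equation}\label{eqlaw}
\frac{\Lambda_{k+1}-\Lambda_k}T=1-2\eps+\frac{4(\eps^2-\chi''(0))}{\Lambda_k}+O\big(\Lambda_k^{-1.1}+(2\eps-1)_+\Lambda_k^{-0.6}\big).
\end{equation}
Moreover, the solution recentred at $\tau_k$ satisfies, at time $\tau_k+\tau$ with $0\le\tau\le T$,
\begin{equation}\label{scale}
\lambda^2=\ell\,\big(1+O(\Lambda_k^{-0.3})\big),\qquad|z|\le C\Lambda_k^{-0.3}\sqrt\ell,\qquad
\ell(\tau):=\frac{m_ke^{(2\eps-1)\tau}}{8\pi\Lambda_k}.
\end{equation}
The constants do not depend on the solution.
\end{prop}

\begin{proof}
\step{Step 1. Size of the remainders.} By \eqref{good}, $L_{k+1}/L_k$ is close to $1$. Hence an inequality $y_{k+1}\le\varrho y_k+CL_k^{-p}$, with $0<p\le1$, implies $y_k\le CL_k^{-p}$ for large $k$. From \eqref{ratio} we get $a_k\le Cm_kL_k^{-0.38}$, and then $X_k\le Cm_kL_k^{-0.36}$.

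It follows that $\sigma_k\le2m_k$, that $L_k=\Lambda_k+O(1)$, and that $\RR_k\le Cm_kL_k^{-0.66}$. A second use of \eqref{ratio} gives $a_k\le Cm_kL_k^{-0.66}$ and $X_k\le Cm_kL_k^{-0.64}$.

We now write $L=L_k$ and take $\tau_k$ as origin of time. By Proposition~\ref{window},
\begin{equation}\label{small}
X+a+\int_0^TY+L|z|^2+|m-m_ke^{(2\eps-1)\tau}|\le Cm_kL^{-0.6}\le C\ell L^{0.4}.
\end{equation}
Since $|m-\int g\theta|\le Ca$, \eqref{logl} gives $8\pi\lambda^2\log\lambda^{-2}=m(1+O(L^{-0.3}))$. This proves \eqref{scale}.

Let $\bar U=U_{\sqrt\ell,0}$. Then $|U-\bar U|\le CL^{-0.3}\bar U$. With $F$ as in \eqref{close}, we deduce
\begin{equation}\label{close2}
\int|g-\bar U|\,F\sqrt\chi\le CL^{-0.3}\sqrt\ell .
\end{equation}

\step{Step 2. The quadratic term.} Let $h=2\chi'$. By \eqref{close2}, $\QQ_h(g)=\QQ_h(\bar U)+O(\ell L^{-0.3})$. Since $S=0$ for $\bar U$, Lemma~\ref{virial} gives
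\[
-\QQ_h(\bar U)=16\pi\ell\int_0^\infty\frac{h-h(0)-sh'}{(\ell+s)^2}\,ds=16\pi\ell\,h'(0)+O(\ell^2L).
\]
Here we used that $(h-h(0)-sh')/s^2$ is the derivative of $(h(0)-h)/s$. Thus
\begin{equation}\label{quad}
-\QQ_{2\chi'}(g)=32\pi\chi''(0)\,\ell+O(\ell L^{-0.3}).
\end{equation}

\step{Step 3. The lag of the signal.} Let $\psi=4\ell/(\ell+s)$, so that $\nabla\psi=-x\bar U$ and $\|\psi\|_2^2=16\pi\ell$. We have $|\nabla\chi-2x|\le C|x|^{3/2}$, and $\int\bar U|P||x|^{3/2}\le C\ell^{3/4}\sqrt Y$ by H\"older's inequality. With \eqref{close2}, this gives
\[
-\int gP\cdot\nabla\chi=2\int q\psi+O(L^{-0.3}\sqrt{\ell Y}).
\]
By \eqref{small}, the time integral of the error is $O(\ell L^{-0.1})$.

To evaluate $\int q\psi$, we compare $w$ with
\[
W=-2\log\frac{\lambda^2+|x-z|^2}s\qquad\text{and}\qquad\bar W=-2\log\frac{\ell+s}s .
\]
By \eqref{gradv}, $\nabla(w-W)=\nabla\phi-P$. Also $\|W\|_{L^1+L^4}\le C(\lambda+|z|)$. The inequality $\|F\|_4\le C(\|\nabla F\|_2+\|F\|_{L^1+L^4})$ then gives $\|w-W\|_4\le C\sqrt{m_k}$. By \eqref{scale}, $|W-\bar W|\le CL^{-0.3}\sqrt\psi$. Therefore
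\[
\|w-\bar W\|_4\le CL^{-0.3}\ell^{1/4}.
\]
On the other hand, $\psi$, $\partial_\tau\psi$ and $x\cdot\nabla\psi$ are $O(\ell^{3/4})$ in $L^{4/3}$, and
\[
(\partial_\tau-\tfrac12x\cdot\nabla)\bar W=-\eps\psi .
\]
We insert \eqref{weq} and integrate by parts in $(\tau,x)$ the term containing $w-\bar W$. This yields
\begin{equation}\label{lag}
2\int_0^Te^{(1-2\eps)\tau}\int q\psi\,dx\,d\tau=-32\pi\eps^2T\ell(0)+O(\ell L^{-0.3}).
\end{equation}

\step{Step 4. Conclusion.} Multiply the first equation of \eqref{mom} by $e^{(1-2\eps)\tau}$ and integrate. By \eqref{recm} and \eqref{scale}, recentring at time $T$ costs $O(\ell L^{-0.3})$. Lemma~\ref{weights}(ii), \eqref{small}, \eqref{quad} and \eqref{lag} give
\[
e^{(1-2\eps)T}m_{k+1}-m_k=-32\pi(\eps^2-\chi''(0))T\ell(0)+O\big(\ell L^{-0.1}+(2\eps-1)_+m_kL^{-0.6}\big).
\]
Dividing by $m_k=8\pi\Lambda_k\ell(0)$ and taking logarithms, we obtain \eqref{eqlaw}.
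\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
By Lemma~\ref{dirac} and the positivity of $g$, \eqref{H} holds on a half-line, and $\Lambda_k\to\infty$.

Let $\eps<1/2$. Then \eqref{eqlaw} gives first $\Lambda_k\sim\nu_0\tau_k$, and next $\Lambda_k=\nu_0\tau_k+O(\log\tau_k)$. Inserting this in \eqref{eqlaw} makes all errors summable, so
\[
\Lambda_k=\nu_0\tau_k+\frac\gamma{\nu_0}\log\tau_k+c+o(1)\qquad\text{for some }c\in\R .
\]
If $\eps=1/2$, then $\Lambda_{k+1}^2-\Lambda_k^2\to2\gamma T$, so $\Lambda_k\sim\sqrt{2\gamma\tau_k}$. In both cases \eqref{scale} shows that the radius $\sqrt t\,\lambda$ of the bubble, in the original variables, is equivalent to a function $\mu(t)$ of the stated form.

By \eqref{scale}, the centre of the bubble moves by $o(\mu(t_k))$ between the times $t_k=e^{\tau_k}$ and $t_{k+1}$. Since $\mu(t_{k+1})/\mu(t_k)\to e^{\eps T}>1$, the centre at time $t$ is $o(\mu(t))$. As $H(g|U)\le3E\to0$, we obtain the convergence in $L^1$. Lemma~\ref{reg}, with $r$ comparable to $\lambda$, bounds $\mu^2f(t,\mu\,\cdot)$ in $C^{1/2}$. The convergence is therefore uniform.
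\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}{\rm(iii)}]
Here $o(1)$ refers to $\eps\downarrow1/2$. By Lemma~\ref{dirac}, Proposition~\ref{law} applies, and $1/\Lambda_k=o(1)$ for large $k$. So \eqref{eqlaw} reads
\[
\frac{\Lambda_{k+1}-\Lambda_k}T=\frac{\gamma(1/2)+o(1)}{\Lambda_k}-(1+o(1))(2\eps-1).
\]
The increments are bounded. They have a fixed sign, and are bounded away from $0$, on each side of the range $|(2\eps-1)\Lambda_k-\gamma(1/2)|\le\eta/4$. Hence $|(2\eps-1)\Lambda_k-\gamma(1/2)|\le\eta/2$ for large $k$. By Lemmas~\ref{stab} and \ref{reg}, $\|g\|_\infty\asymp\lambda^{-2}$, and $\log\lambda^{-2}=\Lambda_k+O(\log\Lambda_k)$ by \eqref{scale}.
\end{proof}

\section{The diffusive regime. End of the proof of Theorem~\ref{th2}}\label{sec6}

In this section $\eps>1/2$ is fixed. We first show that lasting concentration can only take place at the origin.

\begin{lem}\label{pin}
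Given $B$ and $\delta_0>0$, there is $\delta\in(0,1)$ with the following property. If a $B$-bounded solution satisfies $\VV\le\delta$ on $[\tau-1/\delta,\tau]$, then $m(\tau)\le\delta_0$.
\end{lem}

\begin{proof}
Take counterexamples with $\delta=1/k$. After scaling, they give solutions $(f_k,u_k)$ of \eqref{KS} on $[e^{-k},1]$, with $\|u_k(e^{-k})\|_1\le Be^{-k}$ and $\int f_k(1)\chi>\delta_0$. By \eqref{weak} and \eqref{Bbd}, their centres of mass $y_k$ are bounded in $H^1_{loc}((0,1])$, and $|y_k(t)|\le C\sqrt t$. Along a subsequence, $y_k\to y$ locally uniformly and $f_k(t)\rightharpoonup8\pi\delta_{y(t)}$ for every $t$.

By Duhamel's formula, the Fourier transform of $\Delta u_k+f_k$ converges pointwise to
\[
8\pi\Big(e^{-i\xi\cdot y(t)}-\frac{|\xi|^2}\eps\int_0^te^{-(t-r)|\xi|^2/\eps}e^{-i\xi\cdot y(r)}dr\Big).
\]
By \eqref{Bbd} and Fatou's lemma, this function belongs to $L^2(d\xi)$ for almost every $t$. Let $y$ be differentiable at $t$. The substitution $r=t-\eps r'/|\xi|^2$ and dominated convergence show that, as $|\xi|\to\infty$, the function equals
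\[
-8\pi i\eps\,e^{-i\xi\cdot y(t)}\,\frac{\xi}{|\xi|^2}\cdot\frac{dy}{dt}+o(|\xi|^{-1}).
\]
This is not square integrable unless $dy/dt=0$. Hence $y$ is constant, and $y=0$ since $|y(t)|\le C\sqrt t$. As the second moments are bounded and $\chi=o(s)$, we get $\int f_k(1)\chi\to0$, a contradiction.
\end{proof}

\begin{prop}\label{repel}
For every $B$ there is $\delta>0$ with the following property. If a $B$-bounded solution satisfies $\VV(\tau_0)\ge\delta'>0$ and $\VV\le\delta$ on $[\tau_0,\tau^*)$, then $\tau^*-\tau_0\le C(B,\delta')$.
\end{prop}

\begin{proof}
Take $\delta_1$ small, then $\delta_0,T_0$ from Lemma~\ref{entry} and $\delta$ from Lemma~\ref{pin}. With $\tau_*=\tau_0+1/\delta+T_0$, hypothesis \eqref{H} holds, and $A_*=A_*(B,\delta')$ by Lemma~\ref{prop}.

We have $a_{k_0}\le C_B$ and $m_{k_0}\ge c(A_*)$. So Proposition~\ref{cone} gives
\[
\frac{a_k+\RR_k}{m_k}\le C(B,\delta')\varrho^k+C|\log\delta_1|^{-0.38}\qquad(k\ge k_0).
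\]
If $\delta_1$ is small enough, \eqref{W4} then yields $m_{k+1}\ge e^{(\eps-1/2)T}m_k$ for $k\ge k_1(B,\delta')$. Since $m_{k_1}\ge c(B,\delta')$ and $m_k\le C\delta_1$, the number of steps is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}{\rm(i)} and {\rm(ii)}]
\step{Step 1. Mass $8\pi$.} Let $\Nt(f_0,u_0)\Nt\le R$, so that $\VV(0)\ge c_R$. By Proposition~\ref{apriori}, after a time depending only on $R$ the solution is $B_0$-bounded, with $B_0=B_0(\eps)$. At that time $\VV\ge c_R'$ by Lemma~\ref{prop}.

Let $\delta$ be given by Proposition~\ref{repel} for $B_0$. Then $\VV$ exceeds $\delta$ at some later time, bounded in terms of $R$. Every subsequent excursion below $\delta$ starts at the level $\delta$, so its length is at most $C(B_0,\delta)$. By Lemma~\ref{prop}, $\lambda$ is from then on bounded below by a constant depending only on $\eps$.

With Lemma~\ref{reg} and the local theory, we obtain $R_0=R_0(\eps)$, $C_R$ and $T_R\ge1$ such that
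\begin{equation}\label{absorb}
\Nt(g,v)(\tau)\Nt\le C_R\ \text{ for }\tau\ge0,\qquad\Nt(g,v)(\tau)\Nt\le R_0\ \text{ for }\tau\ge T_R .
\end{equation}
This gives the upper bound in \eqref{heat}. The lower bound follows from $m_2\le R_0$.

\step{Step 2. Nearby masses.} We may assume $R\ge2R_0$. Let $(g,v)$ have mass $M$ close to $8\pi$ and initial norm at most $R$. We compare it with the solution issued from $(\frac{8\pi}Mg(0),v(0))$, which has mass $8\pi$ and satisfies \eqref{absorb} with $2R$ in place of $R$. The two data differ by $O(R|M-8\pi|)$.

By Lipschitz dependence, if $|M-8\pi|$ is small in terms of $R$ only, then $(g,v)$ exists on $[0,2T_{2R}]$ and has norm at most $2R_0\le R$ on $[T_{2R},2T_{2R}]$. The rescaled system is autonomous and conserves $M$, so we can restart at time $T_{2R}$ and iterate. The solution is thus global, with norm at most $2R_0$ for $\tau\ge T_{2R}$. This gives \eqref{heat}.
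\end{proof}

\appendix
\section{Construction of the weights}\label{app}

Let $\varpi=e^{V-s/4}$, so that $\LL F=4\varpi^{-1}(s\varpi F')'$. The function $s^2\varpi$ is smooth and positive on $[0,\infty)$, and $V$ decays exponentially. For $F$ of polynomial growth, the only solution of $-\LL G=F$ with polynomial growth and $G(0)=0$ is
\[
\TT F(s)=\int_0^s\frac1{4r\varpi(r)}\int_r^\infty\varpi F\;dr .
\]
If $F$ is Lipschitz, then $s(\TT F)'=F+O(1)$ as $s\to\infty$. The equation then gives $s(\TT F)''=O(1)$.

\step{Proof of Lemma~\ref{weights}{\rm(i)}.} We compute
\[
\frac{\LL\Theta}\Theta=-\frac{4(s+3)}{(s+1)^2}+\frac{s+2}{s+1}\Big(\frac{8(1-e^{-\eps s/4})}s-1\Big).
\]
For $\eps\le1/2$ this is everywhere smaller than $-\nu_0$, and it tends to $-1<-\nu_0$ at infinity. So $\vartheta=\Theta$ is suitable. By continuity, it remains so for $\eps$ slightly larger than $1/2$.

For the other values of $\eps$ we take $\vartheta=\TT\Theta$. Then $\vartheta'/s$ is smooth and positive on $[0,\infty)$, and $\vartheta'\to1$ at infinity. Hence $\vartheta\asymp\Theta$ and $\LL\vartheta=-\Theta\le-\nu_1\vartheta$ for some $\nu_1>0$.

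\step{Solution of \eqref{ode} and proof of Lemma~\ref{weights}{\rm(ii)}.} Let $\eps\le1/2$ and $\Omega=2\eps s-8(1-e^{-\eps s/4})$, so that $0<\Omega\le\eps^2s^2/4$ for $s>0$. Problem \eqref{ode} means $\chi=\TT(4+\nu_0\chi)$ with $0\le\chi\le s$. Since $s=\TT(4+\nu_0s+\Omega)$, monotone iteration from $0$ gives a solution. Any solution satisfies $c/(1+s)\le\chi'\le1$ and
\[
1-\chi'=\frac1{4s\varpi}\int_s^\infty\varpi\,\big(\Omega+\nu_0(r-\chi(r))\big)\,dr .
\]
This first gives $s-\chi=O(s^2|\log s|)$ near $0$. The integral therefore converges at $0$, and $1-\chi'\sim cs$ with $c>0$. Thus $\chi''(0)<0$ and $s-\chi\le C\Theta$. As $\TT\Theta\le\Theta/\nu_1$ and $\nu_0<\nu_1$, the solution is unique.

The equation can be written
\[
4(s\chi''-\chi'+1)=(\nu_0s+\Omega)\chi'-\nu_0\chi,
\]
and the right-hand side is $O(s^2)$ near $0$. At infinity, $s\chi'=\nu_0\chi+O(1)$ and $s\chi''=O(1)$. Hence $\chi'$ is admissible, $\chi=O(s^{\nu_0}+\log s)$ at infinity, and $|\nabla\chi|^2=4s\chi'^2\le C\chi$. For $\eps>1/2$ we have $\LL\chi+4=8(e^{-s/8}-e^{-\eps s/4})\chi'$, which gives the two stated inequalities.

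For $\eps<1/2$, the identity
\begin{equation}\label{s2}
\LL s^2=16s(1-e^{-\eps s/4})-2s^2
\end{equation}
gives $\TT s^2\le s^2/(2\nu_0)$. So $c_*=\sup(s-\chi)/s^2$ satisfies $c_*\le\eps^2/(8\nu_0)+c_*/2$. Therefore $-\chi''(0)\le\eps^2/(2\nu_0)$, which is the announced upper bound on $\gamma$.

\step{Proof of Lemma~\ref{weights}{\rm(iii)}.} For $\varphi_*=F\sqrt\varpi$, the integral defining $\nu_2$ is $\int\varpi|\nabla F|^2$. By \eqref{s2},
\[
\int\varpi|\nabla s^2|^2=-\int\varpi s^2\,\LL s^2<2\int\varpi s^4 .
\]
It remains to cut $s^2$ off near $0$ and near infinity, and to normalize. \qed

\end{document}
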